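\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{condition}{Condition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[A Fefferman--Phong theorem for equations with jumps]{A Fefferman--Phong theorem for Stochastic Differential Equations with Jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterise the jump diffusions which have a $C^\infty$ density with polynomial bounds in small time. The coefficients are smooth and bounded and the jumps are invertible, but the jump measure is otherwise arbitrary. The necessary and sufficient condition is that the control ball of radius $\sqrt t$, obtained by perturbing the noise at a square integrable price, contains a Euclidean ball of radius $t^{1/\beta}$ for some $\beta>0$. The supremum of these $\beta$ is the critical exponent in the density, gradient and subelliptic estimates. For symmetric jumps the condition is deterministic. The proof uses neither Malliavin calculus nor Norris's lemma. As an application we obtain a bracket criterion which gives smooth densities even when the driving noise has a singular law.
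\end{abstract}
\maketitle

\section{Introduction}

Our subject is the equation in $\R^e$
\begin{equation}\label{SDE}
x_t=x+\int_0^tZ(x_{s-})ds+\int_0^tV(x_{s-})dW_s+\int_0^t\!\int_EY(x_{s-},y)(\mu-\nu)(dy,ds),
\end{equation}
where $W$ is a Brownian motion and $\mu$ is a Poisson random measure with compensator $\nu=G(dy)ds$. Many conditions are known to give $x_t$ a smooth density. We look for one which is also necessary, and ask: \textit{exactly which equations \eqref{SDE} have a smooth density whose derivatives are bounded by powers of $1/t$, and with what exponent?}

The first sufficient conditions came from extensions of Malliavin calculus by Bismut \cite{Bi}, L\'eandre \cite{Le} and Bichteler, Gravereaux and Jacod \cite{BGJ}. Picard \cite{Pi} and Ishikawa and Kunita \cite{IK} admitted singular jump measures subject to an order condition. Under a uniform H\"ormander condition generated by the Brownian fields, smoothness was proved for jumps of finite activity in \cite{FLT}. Cass \cite{Ca}, whose paper is our starting point, reached a class of infinite activity jumps by extending Norris's lemma. Brackets of the jump fields are used by Takeuchi \cite{Ta}, Kunita \cite{Ku13} and Zhang \cite{Zh}, and Hao, Peng and Zhang \cite{HPZ} obtained a full H\"ormander theorem for the stable measure.

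None of these conditions is necessary. Exact criteria are known for L\'evy processes, in terms of the characteristic exponent \cite{HW,KS}, and for some one-dimensional equations with additive noise \cite{Kul,BK}. We know of none for nonlinear equations in general. The difficulty is that the answer depends jointly on the geometry of the coefficients and on the arithmetic of the jump sizes. In Section 5 we exhibit two elliptic equations without drift, driven by the same noise, one with a singular law and the other with a smooth density.

For self-adjoint second order operators there is a geometric answer. Fefferman and Phong \cite{FP} proved that a subelliptic estimate holds precisely when the control distance is H\"older continuous. We prove an analogue for \eqref{SDE}. Let $\Phi_s$ be the flow. We may perturb the noise at time $s$ by a map $\psi$, which is either $\exp(aV_i)$, at the price $|a|$, or the jump with mark $y$ or its inverse, at the price $\theta(y)$. Seen from time zero the perturbation is $\Phi_s^{-1}\circ\psi\circ\Phi_s$. The points which can be steered to $x$ by such perturbations, with $s\le t$ and total price at most $\sqrt t$, form a control ball $\cB_t^\theta(x)$. Our main result, Theorem \ref{main}, says that the transition density exists and satisfies
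\[
|\partial_x^a\partial_z^bp_t(x,z)|\le Ct^{-(e+|a|+|b|)/\beta}\quad\text{for all $a,b$ and all }\beta<\alpha
\]
if and only if, for all $\beta<\alpha$ and with probability close to one for small $t$,
\[
B(x,t^{1/\beta})\subset\cB^\theta_t(x),\quad\text{uniformly in $x$ and in $\theta$ with }\textstyle\int\theta^2dG\le1 .
\]
No density, symmetry or scaling is required of $G$. When the jumps are symmetric, $\Phi_s$ may be replaced by the flow of the drift, and the criterion becomes deterministic.

The role usually played by Norris's lemma is taken by a deterministic regularisation lemma. H\"ormander \cite{Ho} built mollifiers from the flows of finitely many vector fields and their brackets. A jump can only be repeated a whole number of times, so we build a mollifier from an arbitrary set of diffeomorphisms near the identity. We borrow from \cite{Gr} the use of the pigeonhole principle to find a scale of slow growth, and from \cite{Gl} the use of convolution to control higher differences. We then argue as in Marchaud's inequality \cite{Ma}. The proof of necessity uses exponentials of the control distance as test functions, in the spirit of \cite{Da}.

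Section 2 collects facts about the flow and the semigroup, and Section 3 proves the regularisation lemma. In Section 4 we introduce the controllability condition and prove the two estimates which connect it with the semigroup. Section 5 contains the main theorem and its application to Lie brackets.

\section{Preliminaries}

Let $G$ be a $\sigma$-finite measure on a measurable space $E$ and let $V=(V_1,\dots,V_d)$. The following conditions, which are the basic ones of \cite{Ca}, are assumed throughout.

\begin{condition}\label{c1}
$Z,V_1,\dots,V_d$ are bounded, together with all their derivatives.
\end{condition}

\begin{condition}\label{c2}
$Y$ is measurable, and there is $\rho\in\bigcap_{2\le p<\infty}L^p(G)$ such that $|D_x^kY(x,y)|\le C_k\rho(y)$ for all $x,y$ and $k\ge0$.
\end{condition}

\begin{condition}\label{c3}
$\sup_{x,y}|(I+D_xY(x,y))^{-1}|<\infty$.
\end{condition}

Thus each $\phi_y=\id+Y(\cdot,y)$ is a diffeomorphism. Products of maps are compositions, and vector fields act as derivations. We write $\|\cdot\|$ for the norm of $L^2(\R^e)$ and for the corresponding operator norm. Constants $C$ and terms $o(1)$ depend only on the equation and on parameters that have been fixed, never on a base point. The next result is standard \cite{FK,Ku04}.

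\begin{theorem}\label{flow}
The solutions of \eqref{SDE} form a flow $x_t=\Phi_t(x)$ of $C^\infty$ diffeomorphisms which is c\`adl\`ag in $C^\infty_{loc}$. The flow $(\Phi_{s+t}\Phi_s^{-1})_{t\ge0}$ is a copy of $\Phi$ independent of $\mathcal F_s$. For all $k\ge0$ and $p<\infty$,
\[
\sup_x\E\sup_{s\le1}\big(|D^k(\Phi_s-\id)(x)|^p+|D\Phi_s(x)^{-1}|^p\big)<\infty .
\]
\end{theorem}

By Sobolev embedding the same moments are bounded for suprema over unit cubes. The It\^o isometry and Doob's inequality similarly give $\E\sup_{s\le t}\|\Phi_s-\id\|^2_{C^k(B(x,2))}\le C_kt$. Hence there are constants $A_k$ such that for all $x$ and $t\le1$
\begin{equation}\label{near}
\P\big(\|\Phi_s-\id\|_{C^k(B(x,2))}\le A_kt^{1/3}\text{ for all }k\ge0,\ s\le t\big)\ge1-t^{1/3}.
\end{equation}
Let $P_tf=\E f\circ\Phi_t$, let $\cL$ be the generator, and let $\cE(f,g)$ be the symmetric bilinear form with
\[
\cE(f)=\cE(f,f)=\sum_{i=1}^d\|V_if\|^2+\int_E\|f\circ\phi_y-f\|^2G(dy).
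\]

\begin{lemma}\label{semi}
For $t\le1$ the operators $P_t$ are uniformly bounded on each Sobolev space $H^l$, $l\in\R$, and have norm at most $\exp(Ct)$ on $L^1$ and on $L^2$. There is a bounded function $c$ such that
\begin{equation}\label{energy}
\langle f,(\cL+\cL^*)g\rangle=-\cE(f,g)+\langle cf,g\rangle,\qquad f\in H^1,\ g\in H^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $P_t^*f=\E[(f/\det D\Phi_t)\circ\Phi_t^{-1}]$. By the chain rule, Jensen's inequality and a change of variables, $P_t^*$ and $P_t$ are bounded on $W^{l,p}$ for $l\in\mathbb N$ and $p=1,2$, provided that $\E|Q(z)|$ and $\E|Q(\Phi_t^{-1}z)|$ are bounded for every polynomial $Q$ in $(D\Phi_t)^{-1}$ and the derivatives of $\Phi_t$. The first bound is Theorem \ref{flow}. The second expectation is at most $\sum_I\E[\sup_I|Q|;\,z\in\Phi_t(I)]$, summed over a tiling by unit cubes. This is bounded by Cauchy--Schwarz, because $\P(z\in\Phi_t(I))$ decays faster than any power of $\mathrm{dist}(z,I)$. Duality and interpolation give all $H^l$.

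By Taylor's formula $\cL$ and $\cL^*$ map $W^{l+2,p}$ into $W^{l,p}$. The function $c=\cL^*1$ is bounded, since $|\det D\phi_y^{-1}-1+\operatorname{div}Y(\cdot,y)|\le C\rho(y)^2$. Integrating $\cL(fg)-f\cL g-g\cL f$ gives \eqref{energy}. Finally $\frac d{dt}\int P_tf=\int cP_tf$ gives the bound on $L^1$, and $(P_tf)^2\le P_t(f^2)$ gives the bound on $L^2$.
\end{proof}

In particular, if $g\in H^\infty$ and $g_t$ is $P_tg$ or $P_t^*g$, then
\begin{equation}\label{dissip}
\tfrac d{dt}\|g_t\|^2=-\cE(g_t)+\langle cg_t,g_t\rangle .
\end{equation}
Let $\Pi_N$ be the Fourier projection onto $\{|\xi|>N\}$. Boundedness on $H^{\pm l}$ shows that frequencies move little: for $1\le N'\le N$ and $t\le1$,
\begin{equation}\label{off}
\|(1-\Pi_{N'})P_t\Pi_N\|+\|\Pi_NP_t(1-\Pi_{N'})\|\le C_l(N'/N)^l .
\end{equation}
We shall measure smoothing by the following decay property.
\begin{itemize}
\item[$(D_\alpha)$] For all $\beta\in(0,\alpha)$ and $k$ we have $\|P_t\Pi_N\|+\|\Pi_NP_t\|\le C_{\beta,k}N^{-k}$ whenever $N^{-\beta}\le t\le1$.
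\end{itemize}

\begin{lemma}\label{soft}
Each of the following statements, required for all $\beta\in(0,\alpha)$, is equivalent to $(D_\alpha)$.

\emph{(a)} For $0<t\le1$ the law of $\Phi_t(x)$ has a density $p_t(x,z)$, smooth in $(x,z)$, and
\begin{equation}\label{a}
|\partial_x^a\partial_z^bp_t(x,z)|\le C_{a,b}\,t^{-(e+|a|+|b|)/\beta}.
\end{equation}

\emph{(b)} For $0<t\le1$ and bounded measurable $f$,
\begin{equation}\label{b}
\|\nabla P_tf\|_\infty\le Ct^{-1/\beta}\|f\|_\infty .
\end{equation}

\emph{(c)} For $U\in C_c^\infty(\R\times\R^e)$,
\begin{equation}\label{c}
\|U\|_{L^2(\R;H^\beta)}\le C\big(\|(\partial_s-\cL)U\|_{L^2}+\|U\|_{L^2}\big).
\end{equation}
Moreover $(D_{1/K})$ holds if there is a density with $|\nabla_zp_t|\le Ct^{-K}$ for $t\le1$.
\end{lemma}

\begin{proof}
We first show that $(D_\alpha)$ holds if, for each $\beta<\alpha$, one of its two norms is $O(N^{-\gamma})$ at $t=N^{-\beta}$ for some $\gamma>0$. Suppose it is the first; for the second take adjoints. Put $N'=N^{1-\epsilon}$ and $t=(N')^{-\beta}$. By \eqref{off},
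\[
\|P_{(j+1)t}\Pi_N\|\le C(N')^{-\gamma}\|P_{jt}\Pi_N\|+C_lN^{-\epsilon l},
\]
so a bounded number of steps produces any power of $1/N$. Also $\|\Pi_NP_s\|\le\|P_s\Pi_{N'}\|+C_lN^{-\epsilon l}$. Since $\epsilon$ is arbitrary, $(D_\alpha)$ follows.

Assume $(D_\alpha)$. Then $P_t:H^{-l}\to L^2$ and $P_t:L^2\to H^l$ have norm at most $Ct^{-l/\beta}$ for all $l\ge0$ and $\beta<\alpha$. Writing $P_t=P_{t/2}P_{t/2}$ and using Sobolev embedding gives (a). For $\beta<\beta'<\alpha$ the bound $\|P_r\|_{L^2\to H^\beta}\le Cr^{-\beta/\beta'}$ is integrable, so (c) follows from
\[
U(s)=P_1U(s-1)+\int_0^1P_r\,\big((\partial_s-\cL)U\big)(s-r)\,dr .
\]
Conversely, by density we may apply \eqref{c} to $U(s)=\chi(s/t)P_sf$, with $f\in H^\infty$ and $0\ne\chi\in C_c^\infty(0,1)$. This gives $\|P_tf\|_{H^\beta}\le Ct^{-1}\|f\|$. Hence $\|\Pi_NP_t\|\le Ct^{-1}N^{-\beta}$, and $(D_\alpha)$ holds.

Let $\Lambda_N$ be the Fourier multiplier $\lambda(\xi/N)$, where $\lambda\in C_c^\infty(B(0,1))$ equals $1$ near $0$. Under (a) the kernel $k(x,z)$ of $(1-\Lambda_N)P_t$ satisfies $|k|\le C_lN^{-l}t^{-(e+l)/\beta}$ for all $l$, and $\int|k(x,z)||z-x|dz\le C$. The latter implies
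\begin{equation}\label{ker}
\textstyle\int|k(x,z)|dz\le C(\sup|k|)^{1/(e+1)}.
\end{equation}
So $\|(1-\Lambda_N)P_t\|_{L^\infty\to L^\infty}\le CN^{-2}$ if $N\ge t^{-1/\beta'}$ and $\beta'<\beta$. Bernstein's inequality, summed over dyadic $N$, gives (b). Under (b) the operator $(1-\Lambda_N)P_t$ has norm at most $Ct^{-1/\beta}/N$ on $L^\infty$ and $C$ on $L^1$. Interpolation and the first paragraph give $(D_\alpha)$. The last assertion follows in the same way from \eqref{ker} for the kernel of $P_t(1-\Lambda_N)$, which is bounded by $Ct^{-K}/N$.
\end{proof}

We call the jumps \textit{symmetric} if $G$ has the same image under $y\mapsto\phi_y$ and $y\mapsto\phi_y^{-1}$. Additive and Marcus equations driven by symmetric L\'evy noise are of this kind, whatever the drift. In this case $\cL=V_0+\cL_0$, where
\begin{align*}
V_0&=Z-\tfrac12\sum_iDV_iV_i-\tfrac12\int_E(\phi_y+\phi_y^{-1}-2\,\id)G(dy)\in C_b^\infty,\\
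\cL_0f&=\tfrac12\sum_iV_i^2f+\tfrac12\int_E(f\circ\phi_y+f\circ\phi_y^{-1}-2f)G(dy).
\end{align*}
We put $\Psi_s=\exp(sV_0)$ and enlarge the $A_k$ so that $\Psi$ also obeys the bounds in \eqref{near}. Integration by parts and the identity
\[
\langle f\circ\phi+f\circ\phi^{-1}-2f,g\rangle=\langle f\circ\phi-f,\,g-(g\circ\phi)\det D\phi\rangle
\]
give
\begin{equation}\label{sector}
|\langle f,\cL_0^*g\rangle|\le C\cE(f)^{1/2}(\cE(g)+\|g\|^2)^{1/2},\qquad f\in H^1,\ g\in H^2.
\end{equation}
For $F\in C_c^\infty$ the functions $F_s=F\circ\Phi_s^{-1}$ solve the stochastic transport equation (compare \cite{CT}), which for symmetric jumps reads
\begin{equation}\label{transport}
dF_s=(\cL_0-V_0)F_s\,ds-\sum_iV_iF_s\,dW^i_s+\int_E(F_{s-}\circ\phi_y^{-1}-F_{s-})(\mu-\nu)(dy,ds).
\end{equation}
To check it against a test function $g$, apply It\^o's formula to $g(\Phi_sz)\det D\Phi_s(z)$ and integrate against $F(z)dz$.

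\section{A regularisation lemma}

We begin by constructing an almost invariant average on a set of maps with small metric entropy.

\begin{lemma}\label{folner}
Let $W_0\subset\dots\subset W_J$ be non-empty sets of diffeomorphisms of $\R^e$ and let $B_0\subset\dots\subset B_J$ be balls. Suppose that at most $\exp H$ elements of $W_J$ can be pairwise more than $h$ apart in the uniform norm on $B_J$. Then there is a finite non-empty $\cA\subset W_{J-1}$ with the following property. Let $g$ satisfy $W_jg\subset W_{j+1}$ and $g^{-1}B_j\subset B_{j+1}$ for all $j<J$. Let $\varphi:W_J\to[-b,b]$ satisfy $|\varphi(w)-\varphi(w')|\le\delta$ whenever $|w-w'|\le h$ on $B_0$. Then
\[
\Big|\frac1{|\cA|}\sum_{w\in\cA}\big(\varphi(wg)-\varphi(w)\big)\Big|\le2b\eta+\delta,\qquad\eta=\exp(H/J)-1 .
\]
\end{lemma}

\begin{proof}
Call a subset of $W_j$ $j$-separated if its elements are pairwise more than $h$ apart on $B_j$, and let $n_j$ be the largest size of such a set. Since $n_0\ge1$, some $j<J$ has $n_{j+1}\le(1+\eta)n_j$. Let $\cA$ be $j$-separated of size $n_j$. Both $\cA$ and $\cA g$ are $(j+1)$-separated. By the assumption on $\varphi$, so is the disjoint union
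\[
\{w\in\cA:\varphi(w)\le\lambda\}\cup\{w\in\cA g:\varphi(w)>\lambda+\delta\}
\]
for each real $\lambda$. Therefore
\[
\#\{w\in\cA:\varphi(wg)-\delta>\lambda\}\le\#\{w\in\cA:\varphi(w)>\lambda\}+\eta|\cA| .
\]
Integrate over $\lambda\in[-b,b]$, and repeat the argument for $-\varphi$.
\end{proof}

The next lemma is the main tool of the paper. Given a set $\cS$ of maps, it provides an average over short products of these maps, after which a bounded function changes by only $O(1/n)$ under any map whose first $n$ powers lie in $\cS$.

\begin{lemma}[Regularisation]\label{reg}
Fix constants $(A'_k)_{k\ge0}$, an integer $M\ge1$ and $0<\epsilon\le1/10$. There are $C$ and $\tau_0>0$, depending only on these data and on $e$, such that the following holds for $\tau\le\tau_0$. Let $\cS$ be any set of diffeomorphisms of $\R^e$, closed under inversion, with
\[
\|g-\id\|_{C^k(B(0,1))}\le A'_k\tau\qquad(g\in\cS,\ k\ge0).
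\]
Then there is a finite convex combination $T$ of operators $f\mapsto f\circ w$, each $w$ a product of at most $\tau^{-\epsilon}$ elements of $\cS$, with the following property. Let $\|D^jf\|_\infty\le\tau^{-jM}$ for $0\le j\le3$, let $n\ge1$, and let $g$ satisfy
\[
g^j\in\cS,\qquad\|g^j-\id\|_{C^2(B(0,1))}\le j/n\qquad(1\le j\le n).
\]
Then $F=Tf$ satisfies, on $B(0,\tau^{1/2})$,
\[
|F\circ g-F|\le C/n,\qquad|F\circ g+F\circ g^{-1}-2F|\le C/n^2 .
\]
\end{lemma}

\begin{proof}
Write $\Delta_gF=F\circ g-F$ and set
\[
q=16M+3,\quad m=\lceil4q^2/\epsilon\rceil,\quad R=\tau^{-\epsilon/(2q)},\quad J=\lfloor3^{-m}R\rfloor,\quad h=\tau^{q-1}.
\]

\textit{Step 1: a length which is stable under conjugation.} Elements of $\cS$ have order $1$. If $a,c$ have orders $i,j$, we give $[a,c]=aca^{-1}c^{-1}$ the order $i+j$. With $a=\id+\tilde a$ and $c=\id+\tilde c$ we have
\begin{equation}\label{comm}
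[a,c]-\id=(\Delta_c\tilde a-\Delta_a\tilde c)\circ(ca)^{-1}.
\end{equation}
By induction, an element of order $j<2q$ is within $C_k\tau^j$ of the identity in $C^k(B(0,1/2))$. Consequently a product $w$ of at most $\tau^{-\epsilon}$ such elements satisfies
\begin{equation}\label{prod}
\|w-\id\|_{C^k(B(0,1/4))}\le C_k\tau^{1-\epsilon}.
\end{equation}
A \textit{word} is a product of letters of orders $j_1,j_2,\ldots<q$, and its \textit{weight} is $\sum_iR^{-j_i}$. Its inverse is a word of the same weight. A word of weight at most $1$ has at most $R^q$ letters, and is a product of at most $4^qR^q$ elements of $\cS$.

We claim that if $w$ has weight at most $1$ and $g$ has weight $\omega\le1/3$, then there is a word $g'$ of weight at most $3\omega$ with
\begin{equation}\label{conj}
|wgw^{-1}-g'|\le h\quad\text{on }B(0,1/8).
\end{equation}
Conjugate $g$ by the letters of $w$ in turn. To conjugate by a letter $a$ of order $i$, replace each letter $c$ by $aca^{-1}=[a,c]c$, and delete $[a,c]$ if its order is $q$ or more. This multiplies the weight by at most $1+R^{-i}$, and the product of these factors is less than $3$. In all we delete at most $R^{2q}=\tau^{-\epsilon}$ commutators. By \eqref{prod} each deletion changes the final map by at most $C\tau^q$, which proves \eqref{conj}.

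\textit{Step 2: differences of high order.} Let $W_j$ consist of the maps represented by words of weight at most $j/J$, and let $B_j=B(0,(1+j/J)\tau^{1/4})$. By \eqref{prod}, each $w\in W_J$ is within $h/4$ on $B_J$ of its Taylor polynomial of degree $4q$, and that polynomial has bounded coefficients. So Lemma \ref{folner} applies with $H=C\log(1/\tau)$, and $2\eta\le R^{-1/2}$ for small $\tau$. Every word $g$ of weight at most $1/J$ is admissible in that lemma, because $C\tau^{1-\epsilon}\le\tau^{1/4}/J$. Define
\[
T_1f=\frac1{|\cA|}\sum_{w\in\cA}f\circ w,\qquad T=T_1^m .
\]
The products occurring in $T$ have at most $m4^qR^q\le\tau^{-\epsilon}$ factors from $\cS$. On $B(0,1/4)$ we have $|\nabla T_1^jf|\le C\tau^{-M}$ for $j\le m$.

Let $b_j$ be the supremum of $|\Delta_g^jT_1^jf(x)|$ over words $g$ of weight at most $3^{m-j}/R$ and points $|x|\le(m-j+1)\tau^{1/3}$. Then $b_0\le1$. For $1\le j\le m$ and such $g$ and $x$ we have
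\[
\Delta_g^jT_1^jf(x)=\frac1{|\cA|}\sum_{w\in\cA}\big(\varphi(wg)-\varphi(w)\big),
\]
where
\[
\varphi(w)=\sum_{l=0}^{j-1}(-1)^{j-1-l}\binom{j-1}l(T_1^{j-1}f)(wg^lx)=\big(\Delta^{j-1}_{wgw^{-1}}T_1^{j-1}f\big)(wx).
\]
The points $g^lx$ lie in $B_0$, so the first expression allows us to take $\delta=C\tau^{-M}h$ in Lemma \ref{folner}. The second expression and \eqref{conj} give $|\varphi|\le b_{j-1}+C\tau^{-M}h$ on $W_J$. Hence $b_j\le R^{-1/2}b_{j-1}+C\tau^{15M+2}$. Since $R^{-m/2}\le\tau^q$, we conclude that
\begin{equation}\label{high}
|\Delta_g^mF(x)|\le\tau^{15M}\qquad(g\in\cS,\ |x|\le\tau^{1/3}).
\end{equation}

\textit{Step 3: differences of low order.} Let $g,n$ be as in the statement, let $2^I\le n<2^{I+1}$, and put $g_i=g^{2^i}$ for $0\le i\le I$. For $k\le m$ let $\omega_k(i)$ be the supremum of $|\Delta_{g_i}^kF|$ on $B(0,k\tau^{1/2})$. For $l\le2$, the operator $\Delta_{g_i}$ maps $C^{l+1}$ of a ball into $C^l$ of a slightly smaller ball with norm at most $C2^{i-I}$. Also $\|F\|_{C^3(B(0,1/4))}\le C\tau^{-3M}$. Together with \eqref{high} this gives
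\[
\omega_m(i)\le\min\big(\tau^{15M},\,C\tau^{-3M}8^{i-I}\big)\le C2^{5(i-I)/2},
\]
where we bounded the minimum by the geometric mean with weights $1/6$ and $5/6$.

The polynomial $(X-1)^k-2^{-k}(X^2-1)^k$ is divisible by $(X-1)^{k+1}$. Substitute composition with $g_i$ for $X$, and recall that $g_i$ moves points by $O(\tau)$. For $k<m$ we obtain
\[
\omega_k(i)\le2^{-k}\omega_k(i+1)+C\omega_{k+1}(i)\quad(i<I),\qquad\omega_k(I)\le2^k .
\]
If $\omega_{k+1}(i)\le C2^{p(i-I)}$ for all $i$, with $p\ne k$, summing this recursion gives $\omega_k(i)\le C2^{\min(p,k)(i-I)}$. The exponent therefore stays at $5/2$ down to $k=3$, and becomes $2$ for $k=2$ and $1$ for $k=1$. Take $i=0$ and note that $F\circ g+F\circ g^{-1}-2F=(\Delta_g^2F)\circ g^{-1}$.
\end{proof}

\section{Uniform controllability condition}

A \textit{toll} is a measurable $\theta:E\to[0,\infty)$ with $\int\theta^2dG\le1$. Given a toll, the \textit{elementary maps} $\psi$ and their costs $|\psi|$ are
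\[
\psi=\exp(aV_i),\quad|\psi|=|a|\quad(1\le i\le d),\qquad\qquad\psi=\phi_y^{\pm1},\quad|\psi|=\theta(y).
\]
A \textit{move} at time $s$ is a map $\Phi_s^{-1}\psi\Phi_s$, and it costs $|\psi|$. A \textit{$t$-chain} is a finite composition of moves at times in $[0,t]$, taken in any order. Its cost is the sum of their costs. The control ball is
\[
\cB_t^\theta(x)=\big\{x':\ \inf_w|w(x')-x|=0\big\},
\]
where $w$ runs over $t$-chains of cost at most $\sqrt t$. For symmetric jumps we make the same definitions with $\Psi_s=\exp(sV_0)$ in place of $\Phi_s$, and write $\cB_t^{0,\theta}(x)$ for the resulting deterministic ball.

The Brownian moves are the flows of the fields $(D\Phi_s)^{-1}V_i(\Phi_s)$ from which the reduced Malliavin matrix is built. As for the jumps, a toll can make any set of marks of small measure expensive, but every set of measure $\lambda$ contains a mark of price at most $\lambda^{-1/2}$. Requiring controllability for all tolls is how the size of $G$ enters.

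\begin{condition}[UC$_\beta$]
There is $h_0>0$ such that, for every toll and all $x,x'$ with $h=|x-x'|\le h_0$, the following holds on an event of probability at least $1/2$. Some $h^\beta$-chain $w$ of cost at most $h^{\beta/2}$ satisfies $|w(x')-x|\le h/2$.
\end{condition}

For symmetric jumps, (UC$^0_\beta$) denotes the same condition with $\Psi$ in place of $\Phi$.

\begin{theorem}\label{suff}
Let $0<\beta\le2$. If \emph{(UC$_\beta$)} holds, or if the jumps are symmetric and \emph{(UC$^0_\beta$)} holds, then $(D_\beta)$ holds.
\end{theorem}

\begin{proof}
Fix $0<\epsilon\le1/10$ and an integer $M\ge1$. Let $t$ be small and let $u\in H^\infty$ be real, with
\begin{equation}\label{survive}
\|u\|=1,\qquad\|\nabla u\|\le t^{-M},\qquad\|P_{2t}u\|\ge1-t^\epsilon .
\end{equation}
Put $u_r=P_ru$. For a family $f=(f_r)$ write $\tn f^2=t^{-1}\int_t^{2t}\|f_r\|^2dr$, and write $f^s$ for the family $(f_{r-s})$. In Steps 1--4 we prove that, uniformly in $u$ as $t\to0$,
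\begin{equation}\label{claim}
\sup_{|v|\le t^{1/\beta}}\frac1t\int_t^{2t}\|u_r(\cdot+v)-u_r\|^2dr=o(1).
\end{equation}

\textit{Step 1: localisation.} By Lemma \ref{semi} and \eqref{dissip}, $\|u_r\|=1+O(t^\epsilon)$ for $r\le2t$, and $\int_0^{2t}\cE(u_r)dr\le Ct^\epsilon$. For $r\in[t,2t]$ the process $u_{r-s}(\Phi_sx)$, $s\le t$, is a martingale. Doob's inequality gives
\begin{equation}\label{doob}
\int\E\sup_{s\le t}|u_{r-s}(\Phi_sx)-u_r(x)|^2dx\le4\int\big(P_t(u_{r-t}^2)-u_r^2\big)dx\le Ct^\epsilon .
\end{equation}
Let $\tau=t^{1/3}$ and $\ell=t^{1/5}$, and take $\chi\in C_c^\infty(B(0,1))$ with $\|\chi\|=1$. For a centre $\zeta\in\R^e$ put
\[
f_r(x)=\ell^{-e/2}\chi((x-\zeta)/\ell)\,u_r(x),
\]
and let $\Omega_\zeta$ be the event in \eqref{near} with $x=\zeta$. Define
\[
\Xi(\zeta)=\int_0^{2t}\cE(f_r)dr+\E\Big[\sup_{s\le t}\tn{f^s\circ\Phi_s-f}^2;\,\Omega_\zeta\Big]+t^{2M+1}\tn{\nabla f}^2 .
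\]
We have $\int\cE(f_r)d\zeta\le2\cE(u_r)+C\ell^{-2}$ and $\int\|\nabla f_r\|^2d\zeta\le Ct^{-2M}$. On $\Omega_\zeta$,
\[
|f_{r-s}(\Phi_sx)-f_r(x)|\le C\ell^{-e/2}1_{\{|x-\zeta|<2\ell\}}\Big(|u_{r-s}(\Phi_sx)-u_r(x)|+\frac\tau\ell|u_r(x)|\Big).
\]
With \eqref{doob} these bounds give $\int\Xi\,d\zeta\le Ct^\epsilon$. So the centres at which $\Xi>t^{\epsilon/2}\tn f^2$ contribute $O(t^{\epsilon/2})$ to $\int\tn f^2d\zeta=1+o(1)$. The average in \eqref{claim} is at most $2\int\tn{f(\cdot+v)-f}^2d\zeta+C|v|^2\ell^{-2}$. It is therefore enough to fix one of the remaining centres, to rescale $f$ so that $\tn f=1$ and $\Xi\le t^{\epsilon/2}$, and to prove that $\tn{f(\cdot+v)-f}=o(1)$.

\textit{Step 2: the toll and the mollifier.} Define a toll by
\[
\theta(y)^2=\tfrac12t^{-\epsilon/2}\int_0^{2t}\|f_r\circ\phi_y-f_r\|^2dr+\frac{\rho(y)^2}{2+2\int\rho^2dG}.
\]
Let $\psi$ be elementary and let $j$ be an integer with $|j||\psi|\le\tau$. Then $\|\psi^j-\id\|_{C^k}\le C_k|j||\psi|$. By telescoping, and using the bound on $\int\|V_if_r\|^2dr$ for the Brownian maps,
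\begin{equation}\label{elem}
\tn{f^s\circ\psi^j-f^s}\le Ct^{\epsilon/4-1/2}|j||\psi|\qquad(0\le s\le t).
\end{equation}
Fix $\kappa\in\{\epsilon/8,\epsilon/24\}$. Call a diffeomorphism $\Theta$ \textit{$\kappa$-good at $s\in[0,t]$} if
\[
\|\Theta-\id\|_{C^k(B(\zeta,2))}\le A_k\tau\ \text{ for all }k,\qquad\tn{f^s\circ\Theta-f}\le t^\kappa .
\]
Let $\cS$ be the set of maps $g=\Theta^{-1}\psi^j\Theta$, where $\Theta$ is $\kappa$-good at some $s$ and $|j||\psi|\le t^{1/2-\kappa}$. These maps satisfy
\begin{equation}\label{size}
\|g-\id\|_{C^k(B(\zeta,1))}\le C_k|j||\psi|\le C_k\tau .
\end{equation}
Compare $f\circ g$ successively with $f^s\circ\psi^j\Theta$, with $f^s\circ\Theta$ and with $f$. By goodness and \eqref{elem} we obtain $\tn{f\circ g-f}\le Ct^\kappa$.

Apply Lemma \ref{reg} to $\cS$, centred at $\zeta$, with $\kappa$ in place of $\epsilon$ and $3M+7$ in place of $M$. Let $Q$ be convolution with a smooth probability density at scale $t^{M+2}$, followed by $T$. The products in $T$ have at most $t^{-\kappa/3}$ factors, and they are within $o(\ell)$ of the identity in $C^1(B(\zeta,1/4))$. Telescoping, and using $\tn{\nabla f}\le t^{-M-1}$, we get
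\begin{equation}\label{Qf}
\tn{Qf-f}\le Ct^{2\kappa/3}.
\end{equation}
The operator $Q$ maps $L^p(B(\zeta,\ell))$ into $L^p(B(\zeta,2\ell))$ with norm at most $C$, for $1\le p\le\infty$.

Now let $F=Q\varphi$, where $|\varphi|\le1$ and $\varphi$ is supported in $B(\zeta,\ell)$. Let $g=\Theta^{-1}\psi\Theta$, with $\Theta$ $\kappa$-good and $\psi$ elementary. Then on $B(\zeta,t^{1/6})$
\begin{equation}\label{lip}
|F\circ g-F|\le Ct^{\kappa-1/2}|\psi|,\qquad|F\circ g+F\circ g^{-1}-2F|\le Ct^{2\kappa-1}|\psi|^2 .
\end{equation}
For $0<|\psi|\le t^{1/2-\kappa}$ this is Lemma \ref{reg} with $n=\lfloor t^{1/2-\kappa}/|\psi|\rfloor$, whose hypotheses follow from \eqref{size}. For larger costs it holds because $|F|\le1$. If $|\psi|=0$ then $\psi=\id$.

\textit{Step 3: proof of \eqref{claim} under} (UC$_\beta$). Take $\kappa=\epsilon/8$. Let $\sigma$ be the infimum of the times $s\le t$ at which $\Phi_s$ is not $\kappa$-good at $s$, with $\inf\emptyset=\infty$. By \eqref{near} and Chebyshev's inequality, $\P(\sigma<\infty)\le t^{1/3}+t^{\epsilon/4}<1/2$. So every event provided by (UC$_\beta$) meets $\{\sigma=\infty\}$, and the chain in (UC$_\beta$) can always be made of maps $g$ as in \eqref{lip}.

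Let $x\in B(\zeta,3\ell)$ and $|v|\le t^{1/\beta}$. Start from $x+v$ and halve the distance to $x$ repeatedly, choosing a new sample point each time. The total cost is at most $\sum_j2^{-j\beta/2}\sqrt t\le C\sqrt t$. By \eqref{size} we never leave $B(\zeta,t^{1/6})$. Since $F$ is continuous, \eqref{lip} gives $|F(x+v)-F(x)|\le Ct^\kappa$.

Thus the linear operator $\varphi\mapsto Q\varphi(\cdot+v)-Q\varphi$ has norm at most $Ct^\kappa$ on $L^\infty(B(\zeta,\ell))$ and at most $C$ on $L^1(B(\zeta,\ell))$. By interpolation its norm on $L^2$ is at most $Ct^{\kappa/2}$. Apply it to each $f_r$ and use \eqref{Qf}. We get $\tn{f(\cdot+v)-f}\le Ct^{\kappa/2}$, as required.

\textit{Step 4: proof of \eqref{claim} under} (UC$^0_\beta$). It suffices to show that $\Psi_s$ is $(\epsilon/24)$-good at $s$ for every $s\le t$. The last two paragraphs then apply with $\kappa=\epsilon/24$.

Keep $\kappa=\epsilon/8$ and $\sigma$ as above. For $x\in B(\zeta,3\ell)$ let $z_s=\Phi_s^{-1}\Psi_sx$. By \eqref{transport}, $F(z_s)=F_s(\Psi_sx)$ has drift $\cL_0F_s(\Psi_sx)$. The predictable quadratic variation of its martingale part has density
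\[
\Big(\sum_i(V_iF_s)^2+\int_E(F_s\circ\phi_y^{-1}-F_s)^2G(dy)\Big)(\Psi_sx).
\]
Now $F_s(\psi\Psi_sx)=F(\Phi_s^{-1}\psi\Phi_sz_s)$, and $|z_s-x|\le C\tau$ for $s<\sigma$. By \eqref{lip} and $\int\theta^2dG\le1$, both the drift and this density are at most $Ct^{2\kappa-1}$ in absolute value before $\sigma$. Hence $\E|F(z_{s\wedge\sigma})-F(x)|\le Ct^\kappa$. Interpolating as before, the operator
\[
\varphi\mapsto\E\big[Q\varphi\circ\Phi_s^{-1}\Psi_s-Q\varphi;\ s<\sigma\big]
\]
has norm at most $Ct^{\kappa/2}$ on $L^2(B(\zeta,\ell))$. Apply it to each $f_r$. By \eqref{Qf} we may replace $Qf$ by $f$. On $\{s<\sigma\}$ we may then replace $f\circ\Phi_s^{-1}$ by $f^s$, with error $Ct^\kappa$. This leaves
\[
\P(s<\sigma)\,\tn{f^s\circ\Psi_s-f}\le Ct^{\epsilon/16},
\]
so $\Psi_s$ is $(\epsilon/24)$-good when $t$ is small.

\textit{Step 5: decay.} Fix $k$ and let $N$ be large. Put $t=N^{-\beta(1-2\epsilon)}$ and $n=\lceil t^{-2\epsilon}\rceil$. Suppose that some real $g$, with $\|g\|=1$ and Fourier support in $\{N<|\xi|\le2N\}$, has $\|P_{2nt}g\|\ge N^{-k}$. Since $(1-t^\epsilon)^n<N^{-k}$, some $u=P_{2jt}g/\|P_{2jt}g\|$ with $j<n$ has $\|P_{2t}u\|\ge1-t^\epsilon$. The denominator is at least $N^{-k}/C$. Hence $\|\nabla u\|\le CN^{k+1}$, and \eqref{survive} holds with an $M$ independent of $N$.

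By \eqref{off}, $\|\Pi_{N^{1-\epsilon}}u_r\|=1+o(1)$ for $r\le2t$. For $|\xi|>N^{1-\epsilon}$, the mean of $|\exp(i\xi\cdot v)-1|^2$ over the ball $|v|\le t^{1/\beta}=N^{2\epsilon-1}$ is at least $1$. This contradicts \eqref{claim}. So $\|P_{2nt}g\|<N^{-k}$ for all such $g$, and $2nt\le4N^{-\beta(1-2\epsilon)^2}$. Sum over dyadic annuli and recall that $\epsilon$ is arbitrary. The first paragraph of the proof of Lemma \ref{soft} now gives $(D_\beta)$.
\end{proof}

We turn to the converse, which yields more than (UC$_\beta$).

\begin{theorem}\label{nec}
Assume $(D_\alpha)$ and let $0<\beta<\alpha$. There are $\gamma,t_0>0$ such that, for every $t\le t_0$, every toll and every $x$, we have $\overline B(x,t^{1/\beta})\subset\cB^\theta_t(x)$ outside an event of probability at most $t^\gamma$. If the jumps are symmetric, then also $\overline B(x,t^{1/\beta})\subset\cB^{0,\theta}_t(x)$.
\end{theorem}

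\begin{proof}
Choose $\beta'\in(\beta,\alpha)$ and $0<\epsilon\le1/10$ with $(1+4\epsilon)/\beta'<1/\beta$. We shall prove the following for small $t$.
\begin{itemize}
\item[$(*)$] With probability at least $1-t^{\epsilon/2}$, each point of $\overline B(x,t^{1/\beta})$ is sent into $\overline B(x,(t/2)^{1/\beta})$ by a $t$-chain of cost at most $2t^{(1+\epsilon)/2}$.
\end{itemize}
The theorem follows by applying $(*)$ at the times $2^{-j}t$ and summing the costs and the probabilities. We replace $\theta$ by $\theta+\rho$, which increases costs and keeps $\int\theta^2dG\le C$. Put
\[
n=\lceil t^{-4\epsilon}\rceil,\quad\delta=t/n,\quad r=t^{1/2+\epsilon},\quad L=t^{-\epsilon/2},\quad h=t^{1+1/\beta}.
\]

\textit{Step 1: an increasing family of test functions.} Let $\sigma_0$ be the first time at which $\|\Phi_s-\id\|_{C^2(B(x,2))}>A_2t^{1/3}$. An \textit{extended $s$-chain} is composed of moves at times in $[0,s]\cap[0,\sigma_0)$ and of translations, where translation by $b$ costs $r|b|/h$. An extended chain of cost at most $2rL$ is within $CrL=o(1)$ of the identity in $C^1(B(x,1/2))$. Let $rd_s(z)$ be the infimum of the costs of extended $s$-chains sending $x$ to $z$, and set
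\[
u_s=\big(\exp(-d_s)-\exp(-L)\big)^+ .
\]
The function $d_s$ is $h^{-1}$-Lipschitz and vanishes at $x$. Translations absorb small errors, so the infimum may be taken over a countable family of chains, and $u_s$ is adapted. It increases with $s$, is supported in $B(x,CrL)$, and satisfies $h^e/C\le\|u_s\|^2\le C$.

For $s<\sigma_0$ put $v_s=(u_s/\det D\Phi_s)\circ\Phi_s^{-1}$, so that $\langle u_s,g\circ\Phi_s\rangle=\langle v_s,g\rangle$. Then
\begin{equation}\label{ev}
\|v_s\|=(1+o(1))\|u_s\|,\qquad\cE(v_s)\le Cr^{-2}\|u_s\|^2 .
\end{equation}
To see the second bound, let $\tilde d=d_s\circ\Phi_s^{-1}$, $\tilde u=u_s\circ\Phi_s^{-1}$ and $\bar u=\exp(-\tilde d)1_{\{\tilde d<L\}}$. For elementary $\psi$ we have $|\tilde d\circ\psi-\tilde d|\le|\psi|/r$, and hence
\[
|\tilde u\circ\psi-\tilde u|\le r^{-1}|\psi|\,(\bar u\circ\psi+\bar u).
\]
Since $\exp(-L)=o(h^e)$, we have $\|\bar u\|\le C\|u_s\|$. With Condition \ref{c3} this gives $\cE(\tilde u)\le Cr^{-2}\|u_s\|^2$. Finally, $v_s$ is the product of $\tilde u$ and a function whose supremum and Lipschitz constant are at most $C$. This proves \eqref{ev}.

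\textit{Step 2: an interval on which $u_s$ hardly grows.} The $n$ non-negative random variables $\log(\|u_{(j+1)\delta}\|^2/\|u_{j\delta}\|^2)$, $j<n$, have sum at most $C\log(1/t)$. One of them therefore has expectation at most $Ct^{4\epsilon}\log(1/t)$. Let $[s_1,s_2]$ be the corresponding deterministic interval. The event
\[
\Omega'=\{\|u_{s_2}\|^2>(1+t^{2\epsilon})\|u_{s_1}\|^2\}\cup\{\sigma_0\le t\}
\]
has probability at most $t^\epsilon$. So $\P(\Omega'|\mathcal F_{s_1})\le t^{\epsilon/2}$ with probability at least $1-t^{\epsilon/2}$. We fix such a history up to $s_1$, and take all expectations conditionally on it. In particular $s_1<\sigma_0$. Multiply all the $u_s$ by one constant so that $\|u_{s_1}\|=1$. We claim that
\begin{equation}\label{keeps}
\|P_\delta^*v_{s_1}\|\ge1-o(1).
\end{equation}

Take $0\le g\in C_c^\infty$ with $\|g-v_{s_1}\|\le t$, and put $g_s=P^*_{s-s_1}g\ge0$. By \eqref{dissip}, $\|g_s\|\le1+o(1)$ and $\int_{s_1}^{s_2}\cE(g_s)ds\le C$. Let
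\[
\sigma=s_2\wedge\sigma_0\wedge\inf\{s>s_1:\|u_s\|^2>1+t^{2\epsilon}\},
\]
and read $u_{\sigma-}$ as $u_{s_1}$ if $\sigma=s_1$. For each $z$, the process $X_s=g_s(\Phi_sz)$ is a non-negative semimartingale with drift $((\cL^*+\cL)g_s)(\Phi_sz)$. As $u_s(z)$ is increasing, summation by parts gives
\[
u_{\sigma-}(z)X_\sigma\ge u_{s_1}(z)X_{s_1}+\int_{(s_1,\sigma]}u_{s-}(z)\,dX_s .
\]
Take expectations and integrate in $z$. We have $u_{s-}=u_s$ for almost every $s$, so \eqref{energy}, \eqref{ev} and Cauchy--Schwarz give
\begin{equation}\label{lower}
\begin{split}
\E\langle u_{\sigma-},g_\sigma\circ\Phi_\sigma\rangle&\ge\langle v_{s_1},g\rangle+\E\int_{s_1}^\sigma\langle v_s,(\cL^*+\cL)g_s\rangle ds\\
&\ge1-o(1)-C\sqrt\delta/r=1-o(1).
\end{split}
\end{equation}
By Condition \ref{c3}, $\det D\Phi_\sigma\ge1/C$ on $B(x,1)$, even if $\Phi$ jumps at $\sigma$. So the pairing on the left is at most $C$, and $\Omega'$ contributes $o(1)$ to its expectation. Off $\Omega'$ we have $\sigma=s_2$ and, by monotonicity,
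\[
\|u_{s_2-}-u_{s_1}\|^2\le\|u_{s_2}\|^2-\|u_{s_1}\|^2\le t^{2\epsilon}.
\]
Since all the functions are non-negative, it follows that
\[
1-o(1)\le\E\langle u_{s_1},g_{s_2}\circ\Phi_{s_2}\rangle=\langle v_{s_1},P_\delta g_{s_2}\rangle\le\|P^*_\delta v_{s_1}\|\,\|g_{s_2}\| .
\]
This proves \eqref{keeps}.

In the symmetric case, repeat the construction with $\Psi$ in place of $\Phi$. Nothing is then random, and $\Omega'$ is empty. In \eqref{lower} the operator $\cL^*+\cL$ becomes $\cL^*+V_0=\cL_0^*-\operatorname{div}V_0$, and \eqref{sector} gives the same lower bound. Thus $\|g_{s_2}\|\ge1-o(1)$, which again gives \eqref{keeps}. The next step applies equally to $\Psi$.

\textit{Step 3: proof of $(*)$.} Let $N=\delta^{-1/\beta'}$, so that $Nt^{1/\beta}=o(1)$. By $(D_\alpha)$ we have $\|P_\delta^*\Pi_N\|=o(1)$. Also $\|P_\delta^*\|\le1+o(1)$ and $\|v_{s_1}\|=1+o(1)$. So \eqref{keeps} forces $\|\Pi_Nv_{s_1}\|=o(1)$. Consequently
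\[
\|v_{s_1}(\cdot+b)-v_{s_1}\|=o(1)\quad\text{uniformly in }|b|\le t^{1/\beta},
\]
and $v_{s_1}$ must be positive at two points which differ by $b$. That is, there are extended chains $w,w'$ of cost less than $rL$ with
\[
\Phi_{s_1}w'(x)=\Phi_{s_1}w(x)+b .
\]
The maps $\Phi_{s_1}w$ and $\Phi_{s_1}w'$ have derivative $I+o(1)$ on $B(x,1/2)$. Hence $(w')^{-1}w(x+b)=x+o(|b|)$. Deleting the translations from $(w')^{-1}w$ moves this point by at most $CLh=o(t^{1/\beta})$, and leaves a $t$-chain of cost at most $2rL$. This proves $(*)$.
\end{proof}

\section{$C^\infty$ density and the controllability condition}

We can now give the main result.

\begin{theorem}\label{main}
Assume Conditions \ref{c1}, \ref{c2} and \ref{c3}, and let $0<\alpha\le2$. The following statements, each required for all $\beta\in(0,\alpha)$, are equivalent.
\begin{itemize}
\item[(a)] The solution of \eqref{SDE} has a $C^\infty$ transition density satisfying \eqref{a}.
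\item[(b)] The gradient estimate \eqref{b} holds.
\item[(c)] The subelliptic estimate \eqref{c} holds.
\item[(d)] Condition \emph{(UC$_\beta$)} holds.
\item[(e)] $\overline B(x,t^{1/\beta})\subset\cB_t^\theta(x)$ with probability tending to $1$ as $t\to0$, uniformly in $x$ and in the toll $\theta$.
\end{itemize}
If the jumps are symmetric, they are also equivalent to the deterministic statement
\begin{itemize}
\item[(f)] there is $t_0>0$ such that $\overline B(x,t^{1/\beta})\subset\cB_t^{0,\theta}(x)$ for all $t\le t_0$, all $x$ and all tolls $\theta$.
\end{itemize}
In particular, there is a smooth density whose derivatives are bounded by powers of $1/t$ for $t\le1$, uniformly in $x$ and $z$, if and only if \emph{(UC$_\beta$)} holds for some $\beta\in(0,2]$.
\end{theorem}

\begin{proof}
By Lemma \ref{soft}, each of (a), (b), (c) is equivalent to $(D_\alpha)$. Theorem \ref{nec} shows that $(D_\alpha)$ implies (e) and, for symmetric jumps, (f). Taking $t=|x-x'|^\beta$, we see that (e) implies (d) and that (f) implies (UC$^0_\beta$). In either case Theorem \ref{suff} gives $(D_\beta)$ for all $\beta<\alpha$, which is $(D_\alpha)$. The final statement follows in the same way, using the last assertion of Lemma \ref{soft}.
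\end{proof}

\begin{remark}
For the truncated isotropic $\alpha$-stable process, the marks within $h/2$ of $x-x'$ have measure at least $h^{-\alpha}/C$. One of them therefore costs at most $Ch^{\alpha/2}$, and we recover the exponent $\alpha$. For $dx^1=dW$, $dx^2=x^1dt$ (with the drift truncated), a budget $\sqrt t$ moves $x^2$ by order $t^{3/2}$, which is Kolmogorov's exponent $2/3$.
\end{remark}

Since (UC$_\beta$) only asks that a distance be halved, it can be verified by first order computations with commutators, much as in the Solovay--Kitaev argument \cite{DN}. We use this to derive a bracket criterion.

Let $0<\delta<1$. Call $K\in C_b^\infty$ a \textit{jump direction} if there is a function $a\in L^2(G)$ with values in $[-1,1]$ such that
\begin{gather*}
\|Y(\cdot,y)-a(y)K\|_{C^k}\le C_k|a(y)|^{1+\delta}\quad\text{whenever }a(y)\ne0,\\
G(|a|>\epsilon)\ge\epsilon^{-\delta}\quad\text{for small }\epsilon .
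\end{gather*}
It satisfies the \textit{order condition} of \cite{Pi} if also $\int_{|a|\le\epsilon}a^2dG\ge\epsilon^{2-\delta}$ for small $\epsilon$. We consider brackets $[U_k,[\dots,[U_2,U_1]\dots]]$, $k\ge1$, whose entries are jump directions or among $V_1,\dots,V_d$. In two cases we also allow $U_2,\dots,U_k$ to be the drift $V_0$. One is that of symmetric jumps. The other is when $\rho\in L^p(G)$ for some $p<1$, and there we put $V_0=Z-\frac12\sum_iDV_iV_i-\int Y(\cdot,y)G(dy)$. Call such a bracket \textit{regular} in each of the following cases:
\begin{itemize}
\item one of its entries is among $V_0,\dots,V_d$;
\item one of its entries satisfies the order condition;
\item it is so long that $(1-\delta/8)^k\le\delta/10$.
\end{itemize}

\begin{theorem}\label{brackets}
Suppose that finitely many regular brackets $K_j$ satisfy
\[
\inf_x\inf_{|\xi|=1}\sum_j(\xi\cdot K_j(x))^2>0 .
\]
Then the statements of Theorem \ref{main} hold for some $\alpha>0$.
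\end{theorem}

\begin{proof}
For symmetric jumps we use chains built from $\Psi$. All estimates are uniform in the toll and in $x$, and error terms are measured in $C^l(B(x,R))$ for any fixed $l$ and $R$. The exponent $\gamma\in(0,1)$ may decrease from line to line, but does not depend on $l$ or $R$.

Say that $w$ \textit{realises} $bK$ if it is a $|b|^\gamma$-chain of cost at most $|b|^\gamma$ and $w=\id+bK+O(|b|^{1+\gamma})$. Then $w^{-1}$ realises $-bK$, so we may ignore signs. Call $K$ \textit{available} if $bK$ is realised with probability tending to $1$ as $b\to0$. Call $K$ \textit{active} if, for each small $\epsilon$, some $bK$ with $\epsilon\le|b|\le\epsilon^\gamma$ is realised by a non-random chain of moves at time $0$. It suffices to show that regular brackets are available. Indeed, we can then write $x-x'=\sum b_jK_j(x')$ with $|b_j|\le C|x-x'|$ and compose the corresponding chains. This gives (UC$_\beta$), or (UC$^0_\beta$), for small $\beta$, and Theorem \ref{suff} applies.

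\textit{The entries.} Each $V_i$, $i\ge1$, is active and available. Let $K$ be a jump direction. By Chebyshev's inequality $G(\epsilon<|a|\le\epsilon^{\delta/4})\ge\epsilon^{-\delta}/2$, so there is a mark with
\begin{equation}\label{cheap}
\epsilon<|a(y)|\le\epsilon^{\delta/4},\qquad\theta(y)\le2|a(y)|^{\delta/2}.
\end{equation}
Hence $K$ is active. For $a=a(y)$ and small $|na|$ we have
\begin{equation}\label{power}
\phi_y^n=\id+naK+O\big(|na|(|na|+|a|^\delta)\big).
\end{equation}
Under the order condition, take $\epsilon=|b|^{1+\delta/4}$. There is a mark with $0<|a|\le\epsilon$ and $\theta(y)\le2|a|\epsilon^{\delta/2-1}$. With $n=\lfloor b/a\rfloor$, the map $\phi_y^n$ costs $O(|b|^{\delta/4})$ and realises $bK$. So $K$ is then available.

\textit{Commutators.} Suppose that $w,w'$ realise $bK,b'K'$ and that $\log|b|\asymp\log|b'|$. By \eqref{comm}, their commutator realises $\pm bb'[K,K']$. Thus the bracket of two active fields is active. The bracket of an active field with an available one is available: given $b$, use activity with $\epsilon=|b|^{1/2}$ and adjust the other parameter.

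\textit{The drift.} We show that $[V_0,K]$ is available if $K$ is active or available. For symmetric jumps, $\Theta=\Psi_s$ satisfies
\begin{equation}\label{theta}
\Theta=\id+sV_0+O(s^{1+\gamma}),
\end{equation}
and conjugating a chain by $\Theta$ only shifts its times by $s$.

Now let $\rho\in L^p$ with $p<1$. Then $\E(\int_0^s\!\int\rho\,d\mu)^p\le Cs$, so the uncompensated jumps up to time $s$ contribute $O(s^{1/p})$ in probability. Iterating \eqref{SDE} twice gives, with probability tending to $1$,
\[
\Phi_s=\id+sV_0+\sum_iW^i_sV_i+\sum_{i,j}DV_jV_i\int_0^sW^i\circ dW^j+O(s^{1+\gamma}).
\]
Let $g$ be the product of the maps $\exp(W_s^iV_i)$ and, for each $i<j$, of one commutator of flows of $V_i$ and $V_j$ chosen to match the coefficient of $[V_i,V_j]$. With probability tending to $1$, $g$ costs at most $s^{1/3}$ and $\Theta=g^{-1}\Phi_s$ satisfies \eqref{theta}. If $w'$ is a chain for the flow restarted at time $s$, then $\Theta^{-1}w'\Theta=\Phi_s^{-1}(gw'g^{-1})\Phi_s$ is a chain for $\Phi$.

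In both cases let $w$ and $w'$ realise $b'K$ for the original and the restarted flow, where $s|b'|=|b|$. Consider the chain
\[
\Theta^{-1}w'\Theta w^{-1}=[\Theta^{-1},w']\,w'w^{-1}.
\]
If $K$ is active, obtain $b'$ from $\epsilon=|b|^{1/2}$ and take $w'=w$. If $K$ is available with exponent $\gamma$, take $s=|b|^{\gamma/4}$, so that $w'w^{-1}=\id+O(|b|^{1+\gamma/2})$. In either case \eqref{comm} shows that the chain realises $\pm b[V_0,K]$. By induction on the length, regular brackets of the first two kinds are available.

\textit{Long brackets.} Let $K$ be a bracket of $k$ jump directions, with $(1-\delta/8)^k\le\delta/10$. Put $h_0=|b|^{1+\delta/4}$. Choose successively a mark $y_j$ for $U_j$ by \eqref{cheap} with $\epsilon=h_{j-1}^{1/2}$. Let $a_j$ be the corresponding value of $|a|$ and put $h_j=h_{j-1}/a_j$. Then $h_{j-1}^{1-\delta/8}\le h_j\le h_{j-1}^{1/2}$. It follows that $\log a_j\asymp\log|b|$, and that $a_*=a_1\cdots a_k=h_0/h_k$ satisfies
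\[
|b|^{1+\delta/4}\le a_*\le|b|^{1+\delta/8}.
\]
Let $m_j=\lceil a_j^{-\delta/4}\rceil$. Then $m_j\theta(y_j)\le|b|^\gamma$ and $a_*m_1\cdots m_k\ge a_*^{1-\delta/4}>|b|$. We can therefore expand
\[
\lfloor|b|/a_*\rfloor=\sum_{j=1}^kn_j\,m_1\cdots m_{j-1},\qquad0\le n_j<m_j .
\]
For each $j$ form the iterated commutator of the maps $\phi_{y_1},\dots,\phi_{y_k}$ raised to the powers $m_1,\dots,m_{j-1},n_j,1,\dots,1$. By \eqref{comm} and \eqref{power} it equals
\[
\id\pm n_jm_1\cdots m_{j-1}a_*\big(K+O(|b|^\gamma)\big).
\]
The product of these $k$ commutators, inverted where necessary, realises $bK$.
\end{proof}

The hypotheses of the main theorem of \cite{Ca} allow one to take $\rho\in L^p(G)$ for some $p<1$, and the brackets in its uniform H\"ormander condition are regular. Theorem \ref{brackets} therefore contains that theorem, without the inequality there which ties the length of the brackets to the activity of the jumps.

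The long brackets show an effect of a different kind. Let $\epsilon_k=2^{-3^k}$, and let $L^1,L^2$ be independent symmetric pure jump L\'evy processes with L\'evy measure
\[
\sum_{k\ge1}\epsilon_k^{-1}(\delta_{\epsilon_k}+\delta_{-\epsilon_k}).
\]
Their characteristic exponent is $O(\epsilon_k)$ at the frequency $2\pi/\epsilon_k$. By the Riemann--Lebesgue lemma, the solution of $dx=dL^1+dL^2$ has a singular law at every time. In contrast, the solution of
\[
dx_t=\cos(x_{t-})\,dL^1_t+\sin(x_{t-})\,dL^2_t
\]
has a $C^\infty$ density with polynomial bounds. Indeed $K_1=\cos x\,\partial_x$ and $K_2=\sin x\,\partial_x$ are jump directions with $\delta=1/3$, and $(\operatorname{ad}K_1)^{2j+1}K_2=\partial_x$ for every $j$. It was known that a drift can regularise a singular noise \cite{Kul,BK}. Here there is no drift, and the smoothing is due to the failure of the jumps to commute.

Two questions remain outside Theorem \ref{main}. It identifies the critical exponent but, unlike the theorem of Fefferman and Phong, does not decide the endpoint $\beta=\alpha$. Nor does it treat smooth densities whose derivatives blow up faster than every power of $1/t$, as happens for L\'evy processes near the Hartman--Wintner threshold.

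\end{document}
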